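\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\begin{document}

\begin{center}
\textbf{Prime factors, roots and cancellation}

\textbf{for elementary equivalence of arbitrary groups}\bigskip
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent \textbf{Abstract.} We show that every group is elementarily
equivalent to a direct product of prime groups, whose multiplicities are
additive and determine its theory. It follows that
$G\times \cdots \times G\equiv H\times \cdots \times H$ ($k\geq 1$ factors on
each side) implies $G\equiv H$ for all groups $G,H$. This proves a conjecture
of L. Manevitz, which C. Lasserre and F. Oger had established for
polycyclic-by-finite groups. We also determine exactly when $A\times G\equiv
B\times H$ holds for $A\equiv B$. In particular, a polycyclic-by-finite factor
can be cancelled whenever $G$ and $H$ are finitely generated. The
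factorization and the uniqueness of roots are also proved for monoids, loops
and rings.\bigskip

\textbf{1. Characterization of elementary equivalence by multiplicities.}\bigskip

This paper describes how direct products of arbitrary groups behave up to
elementary equivalence. We begin with some notation.

The relation $M\equiv N$ means that the groups $M,N$ have the same first-order
theory. All direct products are unrestricted, and the empty product is the
trivial group. For $k\in \mathbb{N}$, the product of $k$ copies of $M$ is
denoted by $\times ^{k}M$. The product of countably infinitely many copies is
denoted by $\times ^{\infty }M$.

The center of $M$ is $Z(M)$, its derived subgroup is $M^{\prime }$, and
$M^{\prime }(h)$ is the set of products of $h$ commutators. If $M$ is abelian,
then $M^{m}$ is the subgroup of $m$-th powers. We regard $\mathbb{Z}$ and
$\mathbb{Q}$ as groups under addition.\bigskip

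S. Feferman and R.L. Vaught proved in [5] that the theory of a direct product
depends only on the theories of its factors. The following converse was
proposed by L. Manevitz in [10, p. 9]:\bigskip

\noindent \textbf{Conjecture.} Two groups $G,H$ which satisfy $\times
^{k}G\equiv \times ^{k}H$ for some $k\geq 2$ are elementarily
equivalent.\bigskip

The corresponding statement is false for sets with a unary function [10]. It
is also false for isomorphism in place of elementary equivalence, even for
countable abelian groups [2].

The known cases of the conjecture rest on a classification up to elementary
equivalence of the groups involved. For abelian groups, it follows from the
invariants of W. Szmielew [16]. F. Oger proved it in [12] for finitely
generated finite-by-nilpotent groups. In [9], C. Lasserre and F. Oger
characterized elementary equivalence for polycyclic-by-finite groups. They
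deduced the conjecture for that class [9, Cor. 2.7], and showed that $A\equiv
B$ and $A\times G\equiv B\times H$ imply $G\equiv H$ when all four groups
belong to it [9, Cor. 2.6]. They left the general conjecture open and expected
it to be false. Related questions were later studied in [14] for partially
commutative groups of varieties.

We prove the conjecture for all groups. No classification is needed, because
Theorem 1.1 below provides a complete system of additive invariants in
general.\bigskip

\noindent \textbf{Definitions.} A group $M$ \emph{divides} a group $N$,
written $M\mid N$, if $N\equiv M\times X$ for some group $X$. A nontrivial
group $P$ is \emph{prime} if $P\equiv X\times Y$ implies $P\equiv X$ or
$P\equiv Y$. We fix a set $\mathcal{P}$ of representatives of the prime groups
modulo $\equiv $. The \emph{multiplicity} of $P\in \mathcal{P}$ in $M$ is
\[
\mu _{P}(M)=\sup \{m\in \mathbb{N}:\ \times ^{m}P\text{ divides }M\}\in
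\mathbb{N}\cup \{\infty \}.
\]

For instance, a nontrivial finite group is prime if and only if it is directly
indecomposable. The group $\mathbb{Q}$ is prime, and its multiplicity is
always $0$ or $\infty $ since $\mathbb{Q}\equiv \mathbb{Q}\times \mathbb{Q}$.
The group $\mathbb{Z}$ is not prime, since it is elementarily equivalent to
the product of the groups of $p$-adic integers.\bigskip

\noindent \textbf{Theorem 1.1.} Let $G,H$ be any groups. Then:

\noindent 1) $\mu _{P}(G\times H)=\mu _{P}(G)+\mu _{P}(H)$ for each $P\in
\mathcal{P}$;

\noindent 2) $G\equiv \prod_{P\in \mathcal{P}}(\times ^{\mu _{P}(G)}P)$;

\noindent 3) we have $G\equiv H$ (resp. $G\mid H$) if and only if $\mu
_{P}(G)=\mu _{P}(H)$ (resp. $\mu _{P}(G)\leq \mu _{P}(H)$) for each $P\in
\mathcal{P}$.\bigskip

For finite groups, this amounts to the Krull-Remak-Schmidt theorem. For
modules, M. Ziegler [19] obtained a decomposition of the same kind into
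indecomposable pure-injective modules. Counting prime factors is also a
familiar method for refinement monoids (see [1]). The multiplicities are
defined in terms of $\equiv $, so they do not replace the algebraic criterion
of [9, Th. 1.1]. What they extend to all groups is the theory of direct
products which was derived from that criterion.

The additivity comes from the next Proposition, which plays the role of [9,
Th. 2.2]. For arbitrary groups, the decompositions can only be obtained up to
elementary equivalence, as $\mathbb{Z}\equiv \mathbb{Z}\times \mathbb{Q}$
shows.\bigskip

\noindent \textbf{Proposition 1.2.} If $A,B,C,D$ are groups with $A\times
B\equiv C\times D$, then there exist groups $C_{1},C_{2},D_{1},D_{2}$ such that
\[
A\equiv C_{1}\times D_{1},\quad B\equiv C_{2}\times D_{2},\quad C\equiv
C_{1}\times C_{2},\quad D\equiv D_{1}\times D_{2}.
\]

The idea is that saturation makes the classical exchange theorems available.
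Algebraically compact modules have the exchange property [20], and an algebra
inherits this property from its center, by P. Crawley and B. J\'{o}nsson [3].
We give a direct proof of the case which we need. The following Lemma is a
form of W.K. Nicholson's criterion for exchange rings [11]. Quadratic equations
of this kind are studied in [8].\bigskip

\noindent \textbf{Lemma 1.3.} Let $W$ be an $\omega _{1}$-saturated module
over a countable ring, let $f\in \mathrm{End}(W)$ and let $g=1-f$. Then there
exists $r\in \mathrm{End}(W)$ such that $(1-rg)(1+fr)=0$.\bigskip

\noindent \textbf{Proof of Lemma 1.3.} By saturation, $W$ is algebraically
compact (see [13, Ch. 2]). By [18, Th. 2], it is therefore a direct summand of
a compact Hausdorff topological module $K$. We write $K=W\oplus V$, where the
sum is only algebraic. We extend $f$ by $0$ on $V$ and we put $h=f-f^{2}$.

The set $\mathrm{End}(K)$ of all endomorphisms of $K$, continuous or not, is
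closed in $K^{K}$. Hence $S=\{f-sh:s\in \mathrm{End}(K)\}$ is compact for
pointwise convergence. It is a semigroup, since
\[
(f-s_{1}h)(f-s_{2}h)=f-(1+fs_{2}+s_{1}f-s_{1}hs_{2})h,
\]
and the map $u\mapsto uv$ is continuous for each $v\in S$. By the
Ellis-Numakura lemma [4], any nonempty compact Hausdorff semigroup with this
continuity property contains an idempotent. Let $e_{0}=f-s_{0}h$ be one.

Let $\rho $ be the projection onto $W$ along $V$. As $e_{0}\rho =e_{0}$, the
restriction $e$ of $\rho e_{0}$ to $W$ is idempotent. From here on we compute
in $\mathrm{End}(W)$. We have $e=f-sfg$, where $s$ is the restriction of $\rho
s_{0}$. Thus $e=(1-sg)f$ and $1-e=(1+sf)g$.

We put $a=e(1-sg)$, $b=(1-e)(1+sf)$ and $r=b-a$. Then $af=e$, $bg=1-e$ and
$er=-a$. It follows that $rgf=(1-e)f-eg=f-e$, and
\[
(1-rg)(1+fr)=1-rg+er=1-bg+ag-a=1-bg-af=0.\quad \blacksquare
\]

The proof of the Proposition uses neither associativity nor inverses. In view
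of Theorem 2.7, we write it in the following setting, which is that of
[3].\bigskip

\noindent \textbf{Definitions.} A \emph{J\'{o}nsson-Tarski algebra} is an
algebra with a binary operation $+$, a constant $0$ and possibly other
operations, such that $x+0=0+x=x$ for each $x$ and $F(0,\ldots ,0)=0$ for each
operation $F$. For subalgebras $X,Y$ of such an algebra $M$, we write
$M=X\times Y$ if $(x,y)\mapsto x+y$ is an isomorphism from their direct product
to $M$.\bigskip

A group, written additively and equipped with its inverse operation, is such
an algebra. Two simple facts about a decomposition $M=X\times Y$ will be used.
First, a subalgebra which is stable under both projections is the direct
product of its two projections. Second, $X$ is isomorphic to the quotient of
$M$ by the least congruence which identifies all elements of $Y$ with $0$. So
any two direct complements of $Y$ are isomorphic.\bigskip

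\noindent \textbf{Proof of Proposition 1.2.} We assume only that $A,B,C,D$ are
J\'{o}nsson-Tarski algebras in a finite language. Elementarily equivalent
structures have isomorphic ultrapowers [15], and ultrapowers commute with
finite products. So we can suppose that $A\times B$ and $C\times D$ are two
decompositions of one algebra $M$. Let $\alpha ,\beta ,\gamma ,\delta $ be the
projections onto $A,B,C,D$. After passing to an elementary extension, we can
also suppose that $(M,\alpha ,\beta ,\gamma ,\delta )$ is $\omega
_{1}$-saturated. Our aim is to replace $B$ by a complement of $A$ which is
stable under $\gamma $ and $\delta $.

First we construct a module $W\subset A$. For groups, it is a subgroup of
$Z(A)$. The map $(x,y)\mapsto \gamma x+\delta y$ is a homomorphism from
$M\times M$ to $M$. Hence
\[
\Psi (a,b_{1},b_{2})=\alpha (\gamma (a+b_{1})+\delta (a+b_{2}))
\]
defines a homomorphism from $A\times B\times B$ to $A$. It satisfies $\Psi
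(a,0,0)=a$, and therefore $\Psi (a,b_{1},b_{2})=a+\Psi (0,b_{1},b_{2})$.
Consequently,
\[
W=\Psi (\{0\}\times B\times B)=\{\alpha \gamma b_{1}+\alpha \delta
b_{2}:b_{1},b_{2}\in B\}
\]
is a subalgebra, and $(a,w)\mapsto a+w$ is a homomorphism from $A\times W$ to
$A$. In particular, $(a_{1}+w_{1})+(a_{2}+w_{2})=(a_{1}+a_{2})+(w_{1}+w_{2})$
for $a_{i}\in A$ and $w_{i}\in W$. Setting some terms equal to $0$, we obtain
$w+a=a+w$ and $(a+w_{1})+w_{2}=a+(w_{1}+w_{2})$.

Thus $(W,+)$ is a commutative monoid. It is a group, since $\alpha \gamma
b+\alpha \delta b=\alpha b=0$ for each $b\in B$. Each operation $F$ is
additive on $W$, so it is the sum of the additive maps $F_{i}:w\mapsto
F(0,\ldots ,w,\ldots ,0)$ applied to its arguments. These maps make $W$ a
module over a countable ring, and the endomorphisms of this module are
endomorphisms of the algebra $W$. The module is definable in $(M,\alpha ,\beta
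,\gamma ,\delta )$, hence $\omega _{1}$-saturated.

Next we show that $W$ is stable under $\alpha \gamma $ and $\alpha \delta $.
Let $q:B\rightarrow W$ be the restriction of $\alpha \gamma $. For each $x\in
M$, applying $\alpha \gamma $ to $\gamma x=\alpha \gamma x+\beta \gamma x$
gives
\begin{equation}
\alpha \gamma x=\alpha \gamma (\alpha \gamma x)+q(\beta \gamma x).
\end{equation}
For $x=b\in B$, this yields $\alpha \gamma (qb)=qb-q(\beta \gamma b)\in W$.
Then we also have $\alpha \gamma (-qb)=-\alpha \gamma (qb)\in W$. As $q(B)$
generates the group $W$, the map $\alpha \gamma $ restricts to an endomorphism
$f$ of $W$. As $\alpha \delta w+\alpha \gamma w=w$ for $w\in W$, the map
$\alpha \delta $ restricts to $g=1-f$. Now (1) gives
\begin{equation}
q(\beta \gamma x)=g(\alpha \gamma x)\quad \text{whenever }\alpha \gamma x\in W.
\end{equation}

We take $r$ as in Lemma 1.3 and we consider the homomorphism $t=rq:B\rightarrow
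W$. The map $a+b\mapsto (a+tb)+b$ is an automorphism of $M$, whose inverse is
obtained by changing $t$ to $-t$. It fixes $A$ and it sends $B$ onto
\[
E=\{tb+b:b\in B\}=\{y\in M:\alpha y=t\beta y\}.
\]
So we have $M=A\times E$ and $E\cong B$.

Let $y=tb+b$ be an element of $E$. We have $\alpha \gamma
y=ftb+qb=(1+fr)qb\in W$. By (2) and the choice of $r$,
\[
t\beta \gamma y=rg(1+fr)qb=(1+fr)qb=\alpha \gamma y,
\]
which means that $\gamma y\in E$. We also have $\alpha \delta y=gtb-qb\in W$
and
\[
\alpha \gamma y+\alpha \delta y=\alpha y=t\beta y=t\beta \gamma y+t\beta
\delta y.
\]
Cancelling in the group $W$, we get $\alpha \delta y=t\beta \delta y$, that is
$\delta y\in E$. It follows that $E=C_{2}\times D_{2}$, where $C_{2}=\gamma
(E)\subset C$ and $D_{2}=\delta (E)\subset D$.

Finally, let $\pi _{1},\pi _{2}$ be the projections of $M=(A\times
D_{2})\times C_{2}$ onto its two factors. For $c\in C$, we have $\pi _{2}c\in
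C$, so $0=\delta c=\delta \pi _{1}c+\delta \pi _{2}c=\delta \pi _{1}c$ and
$\pi _{1}c\in C$. Hence $C=C_{1}\times C_{2}$ with $C_{1}=\pi _{1}(C)$. In the
same way, $D=D_{1}\times D_{2}$ for some $D_{1}$. Then $A$ and $C_{1}\times
D_{1}$ are two direct complements of $E$, so they are
isomorphic.~~$\blacksquare $\bigskip

To prove Theorem 1.1, we must also show that there are enough prime groups.
This is the purpose of the next two lemmas.

We write $M\equiv _{n}N$ if $M$ and $N$ satisfy the same unnested sentences of
quantifier rank at most $n$. We write $M\mid _{n}N$ if $N\equiv _{n}M\times X$
for some $X$. The following classical facts hold in any finite language (see
[7, Section 3.3] for the first and [5, Section 6] for the second):\medskip

\noindent (F1) The relation $\equiv _{n}$ has finitely many classes, each of
which is defined by a sentence, and it is compatible with direct products. The
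relation $\equiv $ is the intersection of the relations $\equiv _{n}$.\medskip

\noindent (F2) If a sentence is true in $\prod_{i\in I}M_{i}$, then there
exists a finite set $I_{0}\subset I$ such that it is true in $\prod_{i\in
J}M_{i}$ whenever $I_{0}\subset J\subset I$.\medskip

The first lemma goes back to F. Galvin [6].\bigskip

\noindent \textbf{Lemma 1.4.} If $M\mid _{n}N$ and $N\mid _{n}M$, then
$M\equiv _{n}N$. Consequently, $\mid _{n}$ is a partial order on the classes
modulo $\equiv _{n}$, and $\mid $ is a partial order on the classes modulo
$\equiv $.\bigskip

\noindent \textbf{Proof of Lemma 1.4.} Suppose that $N\equiv _{n}M\times X$
and $M\equiv _{n}N\times Y$. We apply (F2) to the sentence which defines the
class of $\times ^{\infty }X$, and we obtain an integer $m$ such that $\times
^{m}X\equiv _{n}\times ^{m+1}X$. Iterating $M\equiv _{n}M\times X\times Y$
gives $M\equiv _{n}M\times (\times ^{m}X)\times (\times ^{m}Y)$. The class of
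the last group is unchanged by a further factor $X$. So $N\equiv _{n}M\times
X\equiv _{n}M$.~~$\blacksquare $\bigskip

\noindent \textbf{Lemma 1.5.} For each group $M$ and each $n\in \mathbb{N}$,
there exists a finite product $X$ of groups of $\mathcal{P}$ such that $X\mid
M$ and $X\equiv _{n}M$.\bigskip

\noindent \textbf{Proof of Lemma 1.5.} Let $\mathcal{T}$ be the compact
Hausdorff space of complete theories of groups. By (F1), the direct product
induces a continuous map from $\mathcal{T}\times \mathcal{T}$ to
$\mathcal{T}$. The set of divisors of a given theory is a projection of a fiber
of this map, so it is closed.

We fix $n$ and we argue by induction on the class of $M$ in the finite set of
classes modulo $\equiv _{n}$, ordered by $\mid _{n}$. The theories of the
groups $N$ with $N\mid M$ and $N\equiv _{n}M$ form a nonempty closed set
$\mathcal{F}$. By compactness, each chain in $\mathcal{F}$ has a common divisor
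in $\mathcal{F}$. By Zorn's lemma, there exists a group $N$ whose theory is
minimal in $\mathcal{F}$.

If $N$ is trivial or prime, the conclusion holds. Otherwise, we have $N\equiv
N_{1}\times N_{2}$ with $N_{1}\not\equiv N$ and $N_{2}\not\equiv N$. By
minimality, $N_{i}\not\equiv _{n}M$, so the class of $N_{i}$ is strictly below
that of $M$. The induction hypothesis gives finite products $X_{i}$ of groups
of $\mathcal{P}$ with $X_{i}\mid N_{i}$ and $X_{i}\equiv _{n}N_{i}$. We take
$X=X_{1}\times X_{2}$.~~$\blacksquare $\bigskip

\noindent \textbf{Proof of Theorem 1.1.} In 1), the inequality $\geq $ is
clear. Conversely, suppose that $G\times H\equiv (\times ^{m}P)\times N$. By
$m$ applications of Proposition 1.2, there exist decompositions $P\equiv
X_{i}\times Y_{i}$ for $1\leq i\leq m$ such that $X_{1}\times \cdots \times
X_{m}$ divides $G$ and $Y_{1}\times \cdots \times Y_{m}$ divides $H$. For each
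$i$, we have $X_{i}\equiv P$ or $Y_{i}\equiv P$. Hence $m\leq \mu _{P}(G)+\mu
_{P}(H)$.

Before proving 2), we show the following property for every group $G$:\medskip

\noindent $(\ast )$ If $P_{1},\ldots ,P_{s}\in \mathcal{P}$ are distinct, and
if $m_{1},\ldots ,m_{s}\in \mathbb{N}$ satisfy $m_{j}\leq \mu _{P_{j}}(G)$,
then $\prod_{j=1}^{s}(\times ^{m_{j}}P_{j})$ divides $G$.\medskip

We use induction on $s$, the case $s=0$ being trivial. By Lemma 1.4, we can
number the groups so that none of $P_{2},\ldots ,P_{s}$ divides $P_{1}$. We
write $G\equiv (\times ^{m_{1}}P_{1})\times N$. For $j\geq 2$, we have $\mu
_{P_{j}}(P_{1})=0$, and 1) gives $\mu _{P_{j}}(N)=\mu _{P_{j}}(G)\geq m_{j}$.
The induction hypothesis applied to $N$ proves $(\ast )$.

Now let $G^{\sharp }$ be the product in 2), regarded as a product of prime
groups, and let $n\in \mathbb{N}$. Lemma 1.5 gives a finite product $X$ of
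groups of $\mathcal{P}$ with $X\mid G$ and $X\equiv _{n}G$. Each $P$ occurs at
most $\mu _{P}(G)$ times in $X$, so $X$ is a subproduct of $G^{\sharp }$. By
(F2), we can enlarge it to a finite subproduct $Y$ with $Y\equiv _{n}G^{\sharp
}$. We have $G\mid _{n}Y$ because $X\mid Y$, and $Y\mid G$ by $(\ast )$. By
Lemma 1.4, $G\equiv _{n}Y\equiv _{n}G^{\sharp }$. As $n$ is arbitrary, 2)
follows.

The conditions in 3) are necessary by the definition of $\mu _{P}$. They are
sufficient by 2), since they imply that $G^{\sharp }$ is equal to (resp. is a
direct factor of) $H^{\sharp }$.~~$\blacksquare $\bigskip

\textbf{2. Roots and cancellation.}\bigskip

Part 1) of the next Theorem is Manevitz's conjecture.\bigskip

\noindent \textbf{Theorem 2.1.} Let $G,H$ be any groups and let $k\geq 1$ be
an integer. Then:

\noindent 1) $\times ^{k}G\equiv \times ^{k}H$ if and only if $G\equiv H$;

\noindent 2) $\times ^{k}G$ divides $\times ^{k}H$ if and only if $G$ divides
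$H$;

\noindent 3) for each integer $l\geq 1$ prime to $k$, we have $\times
^{k}G\equiv \times ^{l}H$ if and only if there exists a group $K$ with
$G\equiv \times ^{l}K$ and $H\equiv \times ^{k}K$.\bigskip

\noindent \textbf{Proof.} We have $\mu _{P}(\times ^{k}G)=k\mu _{P}(G)$, and
multiplication by $k$ is strictly increasing on $\mathbb{N}\cup \{\infty \}$.
So 1) and 2) follow from Theorem 1.1.

If $\times ^{k}G\equiv \times ^{l}H$, then $k\mu _{P}(G)=l\mu _{P}(H)$ for
each $P$. Hence $\mu _{P}(G)=l\nu _{P}$ and $\mu _{P}(H)=k\nu _{P}$ for some
$\nu _{P}\in \mathbb{N}\cup \{\infty \}$. The group $K=\prod_{P}(\times ^{\nu
_{P}}P)$ satisfies $\times ^{l}K\cong G^{\sharp }\equiv G$ and $\times
^{k}K\cong H^{\sharp }\equiv H$. The converse is clear.~~$\blacksquare
$\bigskip

\noindent \textbf{Corollary 2.2.} From an integer $k\geq 1$ and a sentence
$\varphi $, one can compute a sentence $\psi $ such that each group $G$
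satisfies $\varphi $ if and only if $\times ^{k}G$ satisfies $\psi $. In
particular, the theory of $G$ is decidable if and only if that of $\times
^{k}G$ is decidable.\bigskip

\noindent \textbf{Proof.} The map $G\mapsto \times ^{k}G$ induces a continuous
map from $\mathcal{T}$ to itself, which is injective by Theorem 2.1. The sets
defined by $\varphi $ and $\lnot \varphi $ thus have disjoint compact images.
Any sentence which is true on the first image and false on the second is a
suitable $\psi $, and such a sentence exists by compactness.

For each sentence $\psi $, replacing every variable by $k$ variables produces
a sentence $\psi ^{\ast }$ which holds in $G$ exactly when $\psi $ holds in
$\times ^{k}G$. We find a suitable $\psi $ by listing the consequences of the
group axioms until one of the form $\varphi \leftrightarrow \psi ^{\ast }$
appears.~~$\blacksquare $\bigskip

Unlike the uniqueness of roots, cancellation requires a hypothesis, even for
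finitely generated groups. Indeed, J.M. Tyrer Jones [17] constructed a
nontrivial finitely generated group $A$ with $A\times A\cong A$. The next
Theorem identifies the exact obstruction.\bigskip

\noindent \textbf{Definitions.} A group $A$ \emph{absorbs} a group $U$ if
$A\times U\equiv A$. We denote by $A_{\infty }$ the product of the groups
$\times ^{\infty }P$ for $P\in \mathcal{P}$ such that $\mu _{P}(A)=\infty
$.\bigskip

\noindent \textbf{Theorem 2.3.} Let $A,B$ be any groups with $A\equiv B$. Then:

\noindent 1) the groups absorbed by $A$ are the divisors of $A_{\infty }$;

\noindent 2) for any groups $G,H$, we have $A\times G\equiv B\times H$ if and
only if $A_{\infty }\times G\equiv A_{\infty }\times H$;

\noindent 3) $A\times G\equiv B\times H$ implies $G\equiv H$ for all groups
$G,H$ if and only if $A$ absorbs no nontrivial group.\bigskip

\noindent \textbf{Proof.} The group $A$ absorbs $A_{\infty }$ because
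$A^{\sharp }\times A_{\infty }\cong A^{\sharp }$. By additivity, $\mu
_{P}(A_{\infty })=0$ if $\mu _{P}(A)$ is finite. Otherwise, $\mu
_{P}(A_{\infty })=\infty $.

By Theorem 1.1, both conditions on a group $U$ in 1) therefore mean that $\mu
_{P}(U)=0$ whenever $\mu _{P}(A)$ is finite. Both conditions in 2) mean that
$\mu _{P}(G)=\mu _{P}(H)$ whenever $\mu _{P}(A)$ is finite.

If $A$ absorbs no nontrivial group, then $A_{\infty }$ is trivial and 2) gives
the cancellation. If $A$ absorbs $U\neq \{1\}$, then the cancellation fails
for $G=U$ and $H=\{1\}$.~~$\blacksquare $\bigskip

Now we compute this obstruction for a class which contains the
polycyclic-by-finite groups.\bigskip

\noindent \textbf{Lemma 2.4.} Let $A$ be a finitely generated group which is
soluble-by-finite, or linear over a field. Suppose that $Z(A)$ is finitely
generated, or that $A^{\prime }=A^{\prime }(h)$ for some $h$. Then each group
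$U$ absorbed by $A$ is abelian, torsion-free and divisible.\bigskip

\noindent \textbf{Proof.} First we bound the integers $n$ for which
$A=C_{0}C_{1}\cdots C_{n}$, where the subgroups $C_{i}$ centralize each other
and $C_{1},\ldots ,C_{n}$ are nonabelian.

If $A$ is linear of degree $m$, then the centralizers of the subgroups
$C_{1}\cdots C_{i}$ in the matrix algebra form a strictly decreasing chain of
subspaces, so $n\leq m^{2}$. Suppose instead that $A/Z(A)$ has a soluble
subgroup $S$ of finite index $m$. The group $A/Z(A)$ is the direct product of
the images of the $C_{i}$, and at least $n$ of these are nontrivial. At most
$\log _{2}m$ of them are insoluble, since $S$ is contained in the product of
its projections. Each nontrivial soluble one contributes a nontrivial direct
factor to the abelianization of $A/Z(A)$, which is finitely generated. So $n$
is again bounded.

Let $\overline{a}$ be a generating $d$-tuple of $A$. The sentence ``the center
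is the centralizer of some $d$-tuple'' holds in $A$, hence in $A\times U$,
hence in $U$. Let $\overline{u}$ be such a tuple in $U$. For $n\geq 1$, we
consider $L=A\times U_{1}\times \cdots \times U_{n}\equiv A$, where each
$(U_{i},\overline{u}_{i})$ is a copy of $(U,\overline{u})$. The subgroups
$AZ(L),U_{1}Z(L),\ldots ,U_{n}Z(L)$ centralize each other and their product is
$L$. Each of them is the centralizer of all but one of the tuples
$\overline{a},\overline{u}_{1},\ldots ,\overline{u}_{n}$. If $U$ were
nonabelian, then the last $n$ of them would be nonabelian. The existence of
such tuples is expressed by a sentence, which would then hold in $A$ for every
$n$. This contradicts the bound above, so $U$ is abelian.

We put $V=Z(A)$ if $Z(A)$ is finitely generated, and $V=A/A^{\prime }$
otherwise. In either case, the same formulas interpret $V$ in $A$ and $V\times
U$ in $A\times U$, so $V\equiv V\times U$. For each prime number $p$, the
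integers $\left\vert \{x\in V:x^{p}=1\}\right\vert $ and $\left\vert
V/V^{p}\right\vert $ are therefore unchanged when $V$ is replaced by $V\times
U$. Thus $U$ has no element of order $p$, and $U=U^{p}$.~~$\blacksquare
$\bigskip

\noindent \textbf{Lemma 2.5.} Let $G,H$ be groups such that $\mathbb{Q}$
embeds neither in $G/G^{\prime }$ nor in $H/H^{\prime }$. If $\mathbb{Q}\times
G\equiv \mathbb{Q}\times H$, then $G\equiv H$.\bigskip

\noindent \textbf{Proof.} Every nontrivial divisor of $\mathbb{Q}$ is
elementarily equivalent to $\mathbb{Q}$. So $\mu _{P}(G)=\mu _{P}(H)$ for
$P\not\equiv \mathbb{Q}$. Suppose that $G\not\equiv H$. Exchanging $G$ and $H$
if necessary, we have $\mu _{\mathbb{Q}}(G)=\infty $ and $\mu
_{\mathbb{Q}}(H)=0$. Then $G\equiv \mathbb{Q}\times H$, and $\mathbb{Q}$ does
not divide $H$.

We claim that $Z(H)^{m}\subset H^{\prime }(h)$ for some $m,h\geq 1$.
Otherwise, for each $i\geq 1$, we choose $y_{i}\in Z(H)$ with
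$y_{i}^{(i!)^{2}}\notin H^{\prime }(i\cdot i!)$. Let $K$ be a nonprincipal
ultrapower of $H$ indexed by these integers. We define a homomorphism $\theta
:\mathbb{Q}\rightarrow Z(K)$ by sending $a/b$, with $b\geq 1$, to the class of
$(y_{i}^{a\cdot i!/b})_{i\geq b}$.

If $\theta $ sent a nonzero element into $K^{\prime }$, we would have $\theta
(j)\in K^{\prime }(l)$ for some integers $j,l\geq 1$. This would give
$y_{i}^{j\cdot i!}\in H^{\prime }(l)$ for some $i\geq \max (j,l)$, and raising
to the power $i!/j$ would contradict the choice of $y_{i}$. So $\theta $
induces an embedding of $\mathbb{Q}$ in $K/K^{\prime }$. As $\mathbb{Q}$ is
divisible, there exists a homomorphism $\pi :K\rightarrow \mathbb{Q}$ such that
$\pi \theta $ is the identity. Then $K=\theta (\mathbb{Q})\times \ker \pi $
and $\mathbb{Q}$ divides $H$. This contradiction proves the claim.

In $L=\mathbb{Q}\times H$, the definable sets $Z(L)^{m}\cap L^{\prime }(j)$
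for $j\geq h$ are all equal to the subgroup $Z(H)^{m}$. The quotient of
$Z(L)^{m}$ by this subgroup is isomorphic to $\mathbb{Q}$. As $G\equiv L$, we
have $Z(G)^{m}\cap G^{\prime }=Z(G)^{m}\cap G^{\prime }(h)$, and
$Z(G)^{m}/(Z(G)^{m}\cap G^{\prime })$ is a nonzero $\mathbb{Q}$-vector space.
It embeds in $G/G^{\prime }$, contrary to the hypothesis.~~$\blacksquare
$\bigskip

\noindent \textbf{Corollary 2.6.} Let $A$ be a polycyclic-by-finite group, or
more generally a group as in Lemma 2.4. Let $B,G,H$ be any groups with
$A\equiv B$ and $A\times G\equiv B\times H$. Then $\mathbb{Q}\times G\equiv
\mathbb{Q}\times H$. If $\mathbb{Q}$ embeds neither in $G/G^{\prime }$ nor in
$H/H^{\prime }$, in particular if $G$ and $H$ are finitely generated, then
$G\equiv H$.\bigskip

\noindent \textbf{Proof.} By Lemma 2.4, $A_{\infty }$ is trivial or
elementarily equivalent to $\mathbb{Q}$. We apply Theorem 2.3, then Lemma
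2.5.~~$\blacksquare $\bigskip

\noindent \textbf{Remark.} The condition on $G/G^{\prime }$ and $H/H^{\prime
}$ cannot be omitted, since $\mathbb{Z}\times \mathbb{Q}\equiv
\mathbb{Z}\times \{0\}$.\bigskip

\noindent \textbf{Theorem 2.7.} Theorems 1.1, 2.1 and 2.3 remain true if
groups are replaced, in the definitions and the statements, by the
J\'{o}nsson-Tarski algebras of a given finite language. For
J\'{o}nsson-Tarski algebras $G,H$ in any language and each integer $k\geq 1$,
$\times ^{k}G\equiv \times ^{k}H$ implies $G\equiv H$. This applies to
monoids, loops, rings, Lie algebras and groups with operators.\bigskip

\noindent \textbf{Proof.} Proposition 1.2 was proved for such algebras in a
finite language. Apart from it, the proofs of the three theorems use only
compactness, (F1) and (F2). For an arbitrary language, we apply the result to
the reducts of $G$ and $H$ to the finite sublanguages which contain $+$ and
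$0$. For rings with identity, we omit the constant $1$, which is
definable.~~$\blacksquare $\bigskip

\noindent \textbf{Remark.} For a set with one binary operation, the existence
of an identity element thus suffices for the uniqueness of roots. Manevitz's
unary example shows that this hypothesis cannot be dropped. Let $G$ consist of
one copy and $H$ of two disjoint copies of $\mathbb{N}$, and define $xy$ to be
the successor of $x$. Then $G\times G\cong H\times H$, since both consist of
countably infinitely many copies of $\mathbb{N}$. But $G\not\equiv H$, since
the number of elements which are not products is $1$ in $G$ and $2$ in
$H$.\bigskip

\begin{center}
\textbf{References}\bigskip
\end{center}

\noindent [1] G. Brookfield, Cancellation in primely generated refinement
monoids, Algebra Universalis 46 (2001), 343-371.

\noindent [2] A.L.S. Corner, On a conjecture of Pierce concerning direct
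decompositions of abelian groups, Proc. Colloq. Abelian Groups (Tihany, 1963),
Akad\'{e}miai Kiad\'{o}, Budapest, 1964, 43-48.

\noindent [3] P. Crawley and B. J\'{o}nsson, Refinements for infinite direct
decompositions of algebraic systems, Pacific J. Math. 14 (1964), 797-855.

\noindent [4] R. Ellis, Distal transformation groups, Pacific J. Math. 8
(1958), 401-405.

\noindent [5] S. Feferman and R.L. Vaught, The first order properties of
products of algebraic systems, Fund. Math. 47 (1959), 57-103.

\noindent [6] F. Galvin, Horn sentences, Ann. Math. Logic 1 (1970), 389-422.

\noindent [7] W. Hodges, Model Theory, Cambridge Univ. Press, Cambridge, 1993.

\noindent [8] D. Khurana, T.Y. Lam and P.P. Nielsen, Exchange elements in
rings, and the equation $XA-BX=I$, Trans. Amer. Math. Soc. 369 (2017), 495-516.

\noindent [9] C. Lasserre and F. Oger, Direct products and elementary
equivalence of polycyclic-by-finite groups, arXiv:1309.2490 (2013).

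\noindent [10] L.M. Manevitz, Applied model theory and metamathematics. An
Abraham Robinson memorial problem list, Israel J. Math. 49 (1984), 3-14.

\noindent [11] W.K. Nicholson, Lifting idempotents and exchange rings, Trans.
Amer. Math. Soc. 229 (1977), 269-278.

\noindent [12] F. Oger, Cancellation and elementary equivalence of finitely
generated finite-by-nilpotent groups, J. London Math. Soc. (2) 44 (1991),
173-183.

\noindent [13] M. Prest, Model Theory and Modules, London Math. Soc. Lecture
Note Series 130, Cambridge Univ. Press, Cambridge, 1988.

\noindent [14] N.S. Romanovskii and E.I. Timoshenko, Elementary equivalence
and direct product decompositions of partially commutative groups of
varieties, Siberian Math. J. 61 (2020), 538-541.

\noindent [15] S. Shelah, Every two elementarily equivalent models have
isomorphic ultrapowers, Israel J. Math. 10 (1971), 224-233.

\noindent [16] W. Szmielew, Elementary properties of abelian groups, Fund.
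Math. 41 (1955), 203-271.

\noindent [17] J.M. Tyrer Jones, Direct products and the Hopf property, J.
Austral. Math. Soc. 17 (1974), 174-196.

\noindent [18] R.B. Warfield, Jr., Purity and algebraic compactness for
modules, Pacific J. Math. 28 (1969), 699-719.

\noindent [19] M. Ziegler, Model theory of modules, Ann. Pure Appl. Logic 26
(1984), 149-213.

\noindent [20] B. Zimmermann-Huisgen and W. Zimmermann, Classes of modules
with the exchange property, J. Algebra 88 (1984), 416-434.

\end{document}
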